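# A phase transition in the Krylov–Safonov theory of nonlocal kinetic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fractional Kolmogorov equation of order $2s$ in non-divergence form, with a measurable kernel comparable to that of the fractional Laplacian. For $s<3/4$ ($s<2/3$ in dimension one), we construct a smooth coefficient for which there is a bounded, nonconstant entire solution. Hence the Krylov–Safonov Hölder estimate is false. For $s$ above a threshold depending only on the dimension, we prove that the estimate is true for every ellipticity ratio.

## 1. Introduction

Let $d\ge1$, $s\in(0,1)$, $\alpha=2s$ and $\nu(dh)=|h|^{-d-\alpha}dh$. Consider
$$\partial_tf+v\cdot\nabla_xf=L_af+g,\tag{1.1}$$
where
$$L_af=\frac12\int_{\mathbb R^d}\big[f(t,x,v+h)+f(t,x,v-h)-2f(t,x,v)\big]\,a(t,x,v,h)\,\nu(dh).$$
We write $a\in\mathcal A(\lambda,\Lambda)$ if $a$ is Borel, even in $h$, and $0<\lambda\le a\le\Lambda$. Evenness is the nonlocal version of non-divergence form, and it is the symmetry of the non-cutoff Boltzmann kernel.

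### Previous results

For constant $a$, Grube [Gr] ($d=1$) and Hou–Zhang [HoZ] (all $d$) proved sharp two-sided bounds for the fundamental solution. A central question is how much of this regularization survives for rough kernels.

In divergence form, much of it does. Imbert and Silvestre [IS1] proved the weak Harnack inequality and the Hölder estimate under a divergence-type cancellation condition. Auscher and Niebel [AN] extended the sharp upper bound to rough kernels symmetric in $(v,v+h)$. The strong Harnack inequality fails on bounded velocity domains even for constant $a$ [KW], but that failure does not affect Hölder regularity.

In non-divergence form, Schauder estimates hold for Hölder continuous kernels [IS2]. Whether evenness can replace the cancellation condition for measurable kernels is the nonlocal kinetic Krylov–Safonov problem, raised in [IS3]. Both neighbouring problems have positive answers.

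* Without the variable $x$, the Hölder estimate holds for every $s$ [BL, CS, SS].
* The second-order kinetic problem, recorded in [Si], was solved in 2026 through an Aleksandrov estimate. See [HaZ] and [L+]; the latter presents a proof found by the AI system Astra.

The second route is unavailable here, because integral Aleksandrov estimates fail for this class of kernels [JX].

### New results

The answer depends on $s$.

**Theorem A.** *Let $0<s<3/4$ if $d\ge2$, and $0<s<2/3$ if $d=1$. There exist $0<\lambda<\Lambda$, a coefficient $a\in\mathcal A(\lambda,\Lambda)\cap C^\infty$, and a bounded nonconstant $f\in C^\infty(\mathbb R^{1+2d})$ that solves (1.1) everywhere with $g=0$.*

The functions $f(R^\alpha t,R^{1+\alpha}x,Rv)$ solve equations of the same class and are not equicontinuous as $R\to\infty$. So **there is no a priori modulus of continuity**, even for smooth entire solutions. The weak Harnack inequality and the lower bound of [Gr, HoZ] also fail in this class, since either would imply the Liouville property.

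Put $Q_r=(-r^\alpha,0]\times B_{r^{1+\alpha}}\times B_r$.

**Theorem B.** *There is $s_*=s_*(d)<1$ with the following property. For every $s\in(s_*,1)$ and all $0<\lambda\le\Lambda$, there are $\vartheta,C>0$ such that*
$$\|f\|_{C^\vartheta(Q_{1/2})}\le C\big(\|f\|_{L^\infty((-1,0]\times B_1\times\mathbb R^d)}+\sup_{Q_1}|g|\big)$$
*whenever $a\in\mathcal A(\lambda,\Lambda)$, and $f$ is bounded and continuous on $(-1,0]\times B_1\times\mathbb R^d$, is $C^2$ in $Q_1$, and satisfies (1.1) in $Q_1$.*

Since $s_*$ does not depend on $\Lambda/\lambda$, some restriction on $s$ in Theorem A is necessary. We do not locate the transition: $s_*$ is not explicit, and the range between the two theorems remains open.

Sections 3–4 prove Theorem A, and Sections 5–6 prove Theorem B.

## 2. Jump processes

Replacing $(t,x)$ by $(-t,-x)$, we work with $\mathcal K_a=\partial_t+v\cdot\nabla_x+L_a$. All probability spaces are standard Borel.

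Call a process *balanced* if two conditions hold:

* its increments are the limit, as $\epsilon\to0$, of the sums of its jumps larger than $\epsilon$;
* its jump measure has compensator $N_t(dh)\,dt$ with $N_t$ even.

This property is preserved by stopping, by predictable linear maps of the jumps, and by deleting jumps according to a predictable even rule. A balanced process with bounded jumps is a local martingale. We write $[W]$ for the quadratic variation $\sum\Delta W\otimes\Delta W$.

A process $Z=(X,V)$ is *admissible* if $dX=V\,dt$ and $V$ is balanced with $N_t=a_t(h)\nu(dh)$, where $a_t$ is predictable and $\lambda\le a_t\le\Lambda$.

**Lemma 1** (cf. [dlP]). *Let $\mathcal M$ be real and balanced, with $\mathcal M_0=0$. At any fixed time, and for $y,z>0$,*
$$\mathbb P(\mathcal M\ge y,\ [\mathcal M]\le z)\le e^{-y^2/2z},\qquad \mathbb Ee^{\mathcal M}\le\big(\mathbb Ee^{2[\mathcal M]}\big)^{1/2}.$$

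*Proof.* By Itô's formula and $\cosh r\le e^{r^2/2}$, the process $\exp(\theta\mathcal M-\theta^2[\mathcal M]/2)$ is a supermartingale. For the first bound take $\theta=y/z$. For the second take $\theta=2$ and use Cauchy–Schwarz. ∎

## 3. Two separated processes give Theorem A

**Proposition 2.** *In the range of Theorem A there exist $\lambda,\Lambda$, admissible processes $Z^1,Z^2$ on $[0,\infty)$ with $a^i_t(h)=\lambda$ for $|h|\le1/2$, and a Borel set $A\subset\mathbb R^{1+2d}$, such that*
$$p(t):=\mathbb P\big((t,Z^1_t)\notin A\big)+\mathbb P\big((t,Z^2_t)\in A\big)$$
*is integrable on $(0,\infty)$.*

*Proof of Theorem A, assuming Proposition 2.* Let $\mu^i_t$ be the law of $Z^i_t$. As in [Gy], let $a^i\in\mathcal A(\lambda,\Lambda)$ be a Borel version of $\mathbb E[a^i_t(h)\mid Z^i_t=z]$. Put $\bar a=a^1$ on $A$ and $\bar a=a^2$ off $A$.

On each set $\{n<t<n+1,\ |h|>1/2\}$, $n\ge0$, the measure $dt\,(\mu^1_t+\mu^2_t)(dz)\,\nu(dh)$ is finite. Approximate $\bar a-\lambda$ there, within $2^{-n}$ in $L^1$, by a smooth compactly supported function that is even in $h$ and takes values in $[0,\Lambda-\lambda]$. Let $a$ be $\lambda$ plus the sum of these functions. By Proposition 2,
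$$e(t):=\sum_{i=1,2}\iint|a-a^i|\,d\nu\,d\mu^i_t$$
is integrable. Fix $t_0>0$ with $\int_{t_0}^\infty e\le1/4$.

Choose $t_n\to\infty$ with $p(t_n)<1/4$. Then choose $\phi_n\in C_c^\infty(\mathbb R^{2d};[0,1])$ with $\int\phi_n\,d(\mu^1_{t_n}-\mu^2_{t_n})\ge1/2$. We solve $\mathcal K_au_n=0$ for $t<t_n$, with $u_n(t_n)=\phi_n$.

Write $L_a=L_\lambda+\mathcal J_t$. The jump operator $\mathcal J_t$ is bounded on every $C_b^k$, locally uniformly in $t$. The semigroup $\mathcal P_r$ of $v\cdot\nabla_x+L_\lambda$ is a shear composed with convolution by the fundamental solution, whose derivatives are integrable [HoZ, Theorem 1.1]. Thus, for $r\le1$, it is bounded on $C_b^k$, and by scaling $\|\mathcal P_r\|_{C_b\to C_b^k}\le Cr^{-k'}$ with $k'=k(1+1/\alpha)$. Iterating Duhamel's formula gives a smooth solution $u_n$, and $0\le u_n\le1$ by the maximum principle.

Duhamel's formula also shows that $F(t)=\|u_n(t)\|_{C^k_b}$ satisfies
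$$F(t)\le Cr^{-k'}+Cr\sup_{[t,t+r]}F\qquad(T-1\le t<t+r\le T\le t_n),$$
with $C$ independent of $n$. Take $r=c(T-t)$ with $c$ small and absorb the last term. This bounds $\sup_{T-1\le t<T}(T-t)^{k'}F(t)$ uniformly in $n$. Time derivatives are controlled by the equation. So a subsequence converges to a smooth entire solution $u$ with $0\le u\le1$.

By Itô's formula, $\frac d{dt}\int u_n\,d\mu^i_t=\int(L_{a^i}-L_a)u_n\,d\mu^i_t$. Hence
$$\int u_n(t_0)\,d(\mu^1_{t_0}-\mu^2_{t_0})\ge\frac12-\int_{t_0}^\infty e\ge\frac14 .$$
This passes to the limit, so $u$ is not constant. ∎

## 4. Proof of Proposition 2

We add symmetric jumps to a weak stable noise so as to keep $(X,V)$ near a moving lattice at every scale. With $N$ scales of ratio $M$, the state then lies in a set of density about $M^{-2\beta dN}$. An accident of probability $M^{-\alpha n}$ enlarges this set by about $M^{\gamma dn}$, and only accidents with $n$ up to about $N$ matter. The point is that $\gamma<2\beta$. A large jump randomizes the velocity at all scales, but it does not move the position.

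### 4.1. Parameters

The hypothesis on $s$ is exactly what allows us to choose $\beta$ with
$$\max\{1,\alpha/d\}<2\beta<\min\{1+\alpha,\,4-2\alpha\}.\tag{4.1}$$
Then $\beta<1$ and $\gamma:=\frac{\alpha+2\beta}{1+\alpha}<2\beta$.

The function $\alpha(r-1)+d(2\beta-\gamma r)_+$ is affine on $[0,1]$ and positive at $0$ and $1$. It is also positive for $r>1$ and grows linearly. So for some $\kappa\in(0,1)$,
$$\alpha(n-N)+d(2\beta N-\gamma n)_+\ge\kappa(N+n)\qquad(N,n\ge0).\tag{4.2}$$

In this section $c$ denotes constants depending only on $d,\alpha,\beta$, and $c_0=\lceil2/\alpha\rceil$. We choose, in this order:

1. a large integer $J>c_0$, and put $\eta=1/J$;
2. a large power of two $M\ge2^J$;
3. small numbers $\delta,\lambda>0$.

Let $q_k=M^k$ for $k\in\mathbb Z$. For $k\ge0$, let $\tau_k$ be the largest power of two not exceeding $M^{\alpha k}$, and let $\ell_k=q_k\tau_k$. Set $\tau_{-1}=0$. Let $P=2^m$ be the largest power of two not exceeding $M^\beta$, and let $R=3m^2$. By (4.1), for large $M$ and all $k\ge0$,
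$$P\mid M,\qquad P^2\mid \ell_{k+1}/\ell_k,\qquad 2\mid\tau_{k+1}/\tau_k,\qquad\tau_{k+c_0}\ge4P\tau_k.\tag{4.3}$$

For the rest of this section, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the corresponding distance to $P\mathbb Z^d$. In *$k$-units*, time, position and velocity are measured in units of $\tau_k$, $\ell_k$ and $q_k$. Put
$$Y_t=X_t-tV_t,\qquad\Theta_t(y,v)=(y+tv,v),\qquad\Gamma_k=P\ell_k\mathbb Z^d\times Pq_k\mathbb Z^d.$$
The pair $(Y,V)$ changes only through jumps: a jump $h$ at time $u$ adds $(-uh,h)$.

### 4.2. The process

The initial state is arbitrary. The velocity is driven by the *noise*, a symmetric Lévy process with Lévy measure $\lambda\nu$, and by controllers of levels $k=0,1,2,\dots$. We describe level $k$ in $k$-units.

For each integer $n\ge1$, the interval $(n,n+1]$ is a *round*. At time $n$ choose $b\in\mathbb Z^d\cap(-P/2,P/2]^d$, as a fixed Borel function of $X_n+V_n$ modulo $P$, such that
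$$\|X_n+V_n+b\|\le1/2 .$$
The round is a *reset* if $n\equiv0$ or $1\pmod P$. It is *played* if it is a reset or if $|b|\le11R$. Otherwise this level does nothing during the round.

A round has $m$ *slots*, and slot $i$ has *nominal time* $n+(2i-1)/P$. Each slot carries three independent variables:

* a fair sign $\varepsilon$;
* a vector $\zeta$, uniform in $[-1,1]^d$;
* a *clock* $\xi$, exponential of rate $M$.

In a played round, let $b_i\in(-P/2,P/2]^d$ be congruent to $2^{i-1}b$ modulo $P$. In slot $i$ the velocity jumps by $\varepsilon(b_i+\delta\zeta)$, at the nominal time plus $\delta\xi$. We call $\varepsilon b_i$ the *nominal jump*. Play stops after the first jump with $\varepsilon=+1$. It also stops, without a jump, at a slot with $b_i=0$ or $\xi>1$.

This is the double-or-nothing strategy modulo $2^m$. It has two properties.

**(P1)** Every partial sum of the nominal jumps of a played round is congruent to $(1-2^i)b$ for some $0\le i\le m$. If no clock of the round exceeds $1$, the total is congruent to $b$.

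**(P2)** A nominal jump of level $j>k$, performed at its nominal time, changes $(Y,V)$ by an element of $\Gamma_k$. Indeed, the change lies in $(\ell_j/P)\mathbb Z^d\times q_j\mathbb Z^d$, and (4.3) applies.

Only finitely many slots occur in bounded time, so the process is well defined. Reveal each clock as it runs, and reveal $(\varepsilon,\zeta)$ when it rings. In the original units, the jump intensity of level $k$ is then even, supported in $q_k/2<|h|\le Pq_k$, and at most $M(\delta\tau_k)^{-1}(2\delta q_k)^{-d}$. Since $\tau_k>q_k^\alpha/2$, summing over $k$ shows that the process is admissible for some $\Lambda$. All control jumps are larger than $1/2$.

### 4.3. Accidents

A control jump of level $j$ has *class* $j$. A noise jump has class $j\in\mathbb Z$ if $q_{j-1}<|h|\le q_j$. Let $W^k$ be the sum of all jumps of class less than $k$.

Fix $N\ge1$ and $t\in[\tau_N,\tau_{N+1})$. Only levels $0,\dots,N$ have acted by time $t$. All estimates below are uniform in the initial state.

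A level $0\le k<N-c_0$ is *turbulent* if some round $I$ of level $k$ that meets $[t-2P\tau_k,t]$ has a clock exceeding $1$, or satisfies
$$\sup_{u\in I}|W^k_u-W^k_{\inf I}|>q_k .$$
Let $\mathcal T$ be the set of turbulent levels.

**Lemma 3.** $\mathbb P(|\mathcal T|>\eta N)\le M^{-3N}$.

*Proof.* Fix a set $K$ of levels. For each $k\in K$ fix a round $I_k$ and a signed coordinate vector $e_k$. We first show that
$$\mathbb P\Big(\sup_{u\in I_k}e_k\cdot(W^k_u-W^k_{\inf I_k})>q_k\ \text{ for all }k\in K\Big)\le e^{-(m^2-1)|K|}.\tag{4.4}$$
Run $e_k\cdot(W^k_u-W^k_{\inf I_k})/q_k$ on $I_k$, and stop it when it exceeds $1$. Let $\mathcal M$ be $m^2$ times the sum of these processes. On the event in (4.4), its final value is at least $m^2|K|$.

A jump $h$ of class $j$ at time $u$ changes $\mathcal M$ by at most $2m^2|h|/q_{k^*}$. Here $k^*$ is the least $k\in K$ with $k>j$ and $u\in I_k$; if there is none, the jump does not contribute. Rounds are nested, so $k^*$ is constant on each round of level $j$.

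For such a round put $\bar b=P$ if it is a reset, and $\bar b=11R$ otherwise. The sum of its squared jumps is at most
$$Q=q_j^2\sum_{i=1}^m\mathbf 1\{\varepsilon_1=\dots=\varepsilon_{i-1}=-1\}\min(2^i\bar b,P)^2 .$$
These variables are independent of each other and of the noise. They satisfy $Q\le mP^2q_j^2$ and $\mathbb EQ\le2m\bar bPq_j^2$. For a noise jump put $Q=|h|^2$. Then
$$2[\mathcal M]\le\Sigma:=8m^4\sum Q/q_{k^*}^2,$$
where the sum runs over rounds and noise jumps. Every term of $\Sigma$ is at most $8m^5P^2/M^2\le1$.

The sum of $\bar b$ over the level $j$ rounds inside $I_k$ is at most $13R\tau_k/\tau_j+2P$. The noise jumps of class less than $k$ in $I_k$ have expected squared sum at most $cM^{\alpha-2}q_k^2$. Therefore
$$\mathbb E\Sigma\le c\,m^7\big(PM^{\alpha-2}+P^2M^{-2}\big)|K|\le|K|,$$
because $\beta<\min(1,2-\alpha)$.

Now use independence, the exponential formula for Poisson sums, and $e^y\le1+2y$ on $[0,1]$. They give $\mathbb Ee^\Sigma\le e^{2|K|}$. Lemma 1 yields $\mathbb Ee^{\mathcal M}\le e^{|K|}$, and (4.4) follows.

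A level can be turbulent for at most $(2P+2)(m+2d)$ reasons, each consisting of a round and either a clock or a signed coordinate. Any $r$ prescribed clocks all exceed $1$ with probability $e^{-Mr}$. Among $r$ reasons, at least half are of one type. So, for large $M$,
$$\mathbb P(K\subset\mathcal T)\le\big[(2P+2)(m+2d)e^{-(m^2-1)/2}\big]^{|K|}\le(2M^3)^{-J|K|}.$$
Sum over the at most $2^N$ sets with $|K|>\eta N$. ∎

A jump at time $u\le t$ has *age* $l\ge0$ if $\tau_{l-1}\le t-u<\tau_l$. A jump of class $j\ge0$ and age $l\le N$ is a *shock* if it is

* a noise jump with $j\ge l-c_0$, or
* a control jump with $j\ge l+J$.

Put $S_l=0$ if there is no shock of age $l$. Otherwise let $S_l$ be the least $n\ge J$ such that the control shocks of age $l$ have class at most $l+n$, and the noise shocks of age $l$ have total size at most $q_{l+n}$. Let $S=\sum_{l\le N}S_l$. At most $\eta S$ ages carry shocks.

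Jumps of level $j$ are at least $\tau_j/P$ apart, so each class contributes at most one control shock of a given age. Hence
$$\text{the shocks of age $l$ have total size at most }(2P+1)q_{l+S_l}\le q_{l+S_l+1}.\tag{4.5}$$

**Lemma 4.** *For every $n\ge0$,*
$$\int_{\tau_N}^{\tau_{N+1}}\mathbb P(S=n)\,dt\le\tau_{N+1}\,2^{N+n}M^{-(\alpha-3\eta)n}.$$

*Proof.* Fix one of the at most $2^{N+n}$ possible values $(n_l)$ of $(S_l)$. For each $l$ with $n_l>0$, minimality gives one of two alternatives.

(a) There is a noise shock of age $l$. If $n_l>J$, these shocks have total size greater than $q_{l+n_l-1}$.

(b) There is a control jump of age $l$ and class $j=l+n_l$.

Fix the alternative for each $l$.

*Alternative (a).* The number $\mathcal N$ of noise shocks of age $l$ is Poisson, with mean at most $C_M\lambda$. Each has tail $\mathbb P(|h|>r)\le(q_l/r)^\alpha$. So (a) has probability at most $\mathbb E\mathcal N$ if $n_l=J$, and at most $\mathbb E[\mathcal N^{1+\alpha}]M^{-\alpha(n_l-1)}$ otherwise. For small $\lambda$, both bounds are at most $M^{-\alpha n_l}$. These events are independent of each other and of the clocks.

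*Alternative (b).* List the pairs as $(l_i,j_i)$, $1\le i\le r$. The $j_i$ are distinct, since two jumps of level $j$ cannot both lie within $\tau_{j-J}$ of $t$. Order them so that $j_1>\dots>j_r$. Put $w_i=\max(\tau_{l_i},\delta\tau_{j_i})$, so that $2w_i<\tau_{j_i}/P$.

Alternative (b) requires $t\in u_i+[0,2w_i]$ for a nominal time $u_i$ of level $j_i$, which is then unique. The clock of that slot must also fall in an interval of length $\tau_{l_i}/(\delta\tau_{j_i})$. These clock events are independent, with probabilities at most $M\tau_{l_i}/w_i$.

We count the possible sequences $(u_i)$. There are at most $P\tau_{N+1}/\tau_{j_1}$ choices of $u_1$. The difference $u_{i+1}-u_i$ lies in $[-2w_{i+1},2w_i]$ and is an odd multiple of $\tau_{j_{i+1}}/P$. It is therefore positive, and has at most $2Pw_i/\tau_{j_{i+1}}$ possible values. So the possible $t$ form a set of measure at most $\tau_{N+1}\prod_i(2Pw_i/\tau_{j_i})$.

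Consequently the probability of all the events (b), integrated in $t$, is at most
$$\tau_{N+1}\prod_i\frac{2PM\tau_{l_i}}{\tau_{j_i}}\le\tau_{N+1}\prod_i4PM^{1-\alpha n_{l_i}} .$$
Including the choice of alternative, each of the at most $\eta n$ ages costs an extra factor $8PM\le M^3$. ∎

### 4.4. Confinement

A level $k\in\{0,\dots,N\}$ is *damaged* if $k\ge N-c_0$, or $k\in\mathcal T$, or
$$l-c_0\le k\le l+\frac{S_l}{1+\alpha}\quad\text{for some $l$ with }S_l>0 .$$
The other levels are *intact*. A *run* is a maximal interval of intact levels.

For $u\le t$ put $\hat Z_u=(X_u+(t-u)V_u,\,V_u)$. Then $\hat Z_t=Z_t$, and a jump $h$ at time $u$ adds $((t-u)h,h)$ to $\hat Z$. A *$k$-cell* is a box of the grid $\ell_k\mathbb Z^d\times q_k\mathbb Z^d$.

**Lemma 5.** *Let $k$ lie in a run whose lowest level is $k_-$. Then $\hat Z_{t-\tau_{k_-}}$ lies in a deterministic, $\Theta_t\Gamma_N$-invariant set $G=G(t,k,k_-)$. In each $(k+1)$-cell, the $k$-cells meeting $G$ occupy a fraction at most $M^{-2\beta d+\eta}$.*

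*Proof.* Let $t'=t-\tau_{k_-}$. A jump in $(t-\tau_{k+c_0},t']$ has age $l\in(k_-,k+c_0]$. It cannot be a shock, since that would damage level $\min(l,k)$. So in this interval all noise jumps have class less than $k$, and all control jumps have class less than $k+c_0+J$.

Use $k$-units. Consider a played round $n\ge t-2P$ and a time $u\in[n,n+1]$ with $u\le t'$. Put $\Xi_u=X_u-(u-n)V_u=Y_u+nV_u$. A jump $h$ at time $r$ adds $(-(r-n)h,h)$ to $(\Xi,V)$. There are three contributions on $(n,u]$.

* Level $k$ is not turbulent. So $W^k$ changes $V$ by at most $1$, and changes $\Xi$ by $\int_n^u(W^k_r-W^k_u)\,dr$, which has size at most $2$.
* There are at most $m(c_0+J)$ jumps of higher levels. By (P2) they contribute an element of $P\mathbb Z^{2d}$, plus an error at most $1$ if $\delta$ is small.
* Level $k$ changes $V$ by its nominal partial sum $\sigma_u$, up to an error $m\delta$. It changes $\Xi$ by at most $m\cdot(2m/P)\cdot P=2m^2$.

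Therefore
$$\|\Xi_u-X_n\|\le R,\qquad\|V_u-V_n-\sigma_u\|\le R.\tag{4.6}$$

At $u=n+1$ we have $\Xi_u=X_{n+1}-V_{n+1}$ and $\sigma_u\equiv b$. Hence $\|X_{n+1}\|\le3R$. If also $\|X_n\|\le3R$, then $\|V_{n+1}\|\le7R$. In that case the next round has $|b|\le11R$, so it is played.

Now let $n=\lfloor t'\rfloor$. There is a multiple $n_0$ of $P$ in $[n-P-1,n-2]$. Rounds $n_0$ and $n_0+1$ are resets. By induction all rounds from $n_0$ to $n$ are played. Moreover $\|X_n\|\le3R$, $\|V_n\|\le7R$, and round $n$ has $|b|\le11R$.

By (4.6) and (P1), $\hat Z_{t'}$ lies in the set $G$ of all $(x,v)$ such that
$$\|x-(t-n)v\|\le4R,\qquad\|v-(1-2^i)b\|\le8R$$
for some $0\le i\le m$ and some $b\in\mathbb Z^d$ with $|b|\le11R$.

Since $0\le t-n\le2$, a unit cell meeting $G$ satisfies the same inequalities with $4R+3$ and $8R+1$. The sides of a $(k+1)$-cell are multiples of $P$. So the fraction is at most $m^cP^{-2d}\le M^{-2\beta d+\eta}$. ∎

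**Lemma 6.** *Let $k$ be intact and $-1\le k'<k$. Then $\hat Z_{t-\tau_{k'}}-\hat Z_{t-\tau_k}$ lies in a union of at most*
$$M^c\prod_{k'<l\le k,\ S_l>0}M^{\,c+d\alpha S_l/(1+\alpha)}$$
*$k$-cells, determined by $t,k,k'$ and $(S_l)$.*

*Proof.* Use $k$-units. The relevant jumps have ages in $(k',k]$, and their time interval meets at most two rounds of level $k$. So $W^k$ contributes at most $4$ to each coordinate. Every noise jump of class at least $k$ in this interval is a shock. The remaining jumps are of three kinds.

*Control jumps of class $k\le j<k+c_0$.* There are at most $2mc_0$ of them, and they contribute at most $M^c$.

*Control jumps of class $j\ge k+c_0$ that are not shocks.* Here $j<k+J$, so for small $\delta$ their nominal times lie in $[t-2,t]$. The nominal times of all slots of levels at least $k+c_0$ are distinct, by their $2$-adic valuations. They are multiples of $\tau_{k+c_0}/(P\tau_k)\ge4$. So at most one slot is involved, and it is deterministic. Its contribution is within distance $1$ of one of $(P+1)^d$ deterministic vectors.

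*Shocks of age $l$.* Since $k\ge l$ is intact, $k>l+S_l/(1+\alpha)$. By (4.5), these shocks change the position by at most $2M^{(1+\alpha)(l-k)+S_l+1}\le2M$. They change the velocity by at most $M^{l-k+S_l+1}\le M^{1+\alpha S_l/(1+\alpha)}$.

Add these contributions and bound the sums by products. ∎

**Lemma 7.** *There are deterministic, $\Theta_t\Gamma_N$-invariant sets $E_0(t)\subset E_1(t)\subset\cdots$, Borel in $(t,z)$ and independent of the initial state, such that $Z_t\in E_S(t)$ whenever $|\mathcal T|\le\eta N$. Their densities in $\mathbb R^{2d}/\Theta_t\Gamma_N$ satisfy*
$$\operatorname{dens}E_n(t)\le M^{\,c-d(2\beta N-\gamma n)+c\eta(N+n)} .$$

*Proof.* Fix the pattern $(\mathcal T,(S_l))$. Let $k_1>\dots>k_r$ be the lowest levels of the runs, and put $k_{r+1}=-1$. Then $r\le1+|\mathcal T|+\eta S$. The number $U$ of intact levels satisfies
$$N\ge U\ge N-c_0-|\mathcal T|-(c_0+1)\eta S-\frac S{1+\alpha}.$$

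If $r=0$, take the whole space. Otherwise subtract from the path $\hat Z$ one element of $\Theta_t\Gamma_N$, so that $\hat Z_{t-\tau_{k_1}}$ lies in the fundamental domain $[0,P\ell_N)^d\times[0,Pq_N)^d$. This domain lies in one $(N+1)$-cell, whose volume is at most $M^c$ times larger.

Starting from that cell, do the following for $k=N,\dots,0$.

1. Subdivide the current cells into $k$-cells.
2. If $k$ is intact, discard the cells that miss the set $G$ of Lemma 5.
3. If $k=k_i$, form the Minkowski sum with the set of Lemma 6 for $k'=k_{i+1}$.

After stage $k_i$, the cells contain $\hat Z_{t-\tau_{k_{i+1}}}$. So the final set contains $Z_t$ modulo the lattice. Its periodization has density at most
$$M^c\cdot M^{(-2\beta d+\eta)U}\cdot M^{\,c(r+\eta S)+d\alpha S/(1+\alpha)} .$$
Let $E_n(t)$ be the union of these periodic sets over the at most $2^{2N+n+1}$ patterns with $|\mathcal T|\le\eta N$ and $S\le n$. The bounds on $r$ and $U$, and the definition of $\gamma$, give the claim. All selections are made by explicit Borel conditions on $t$. ∎

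### 4.5. Separation

Put $E_\infty(t)=\mathbb R^{2d}$ and $\operatorname{rk}_t(z)=\min\{n\le\infty:z\in E_n(t)\}$. Densities are at most $1$, so Lemmas 3, 4 and 7, together with (4.2), give
$$\begin{aligned}\int_{\tau_N}^{\tau_{N+1}}\mathbb E\operatorname{dens}E_{\operatorname{rk}_t(Z_t)}(t)\,dt&\le\tau_{N+1}M^{-3N}+M^c\sum_{n\ge0}M^{-(\kappa-c\eta)(N+n)}\\&\le CM^{-\kappa N/2}.\end{aligned}\tag{4.7}$$
Here $J$ is chosen so that $c\eta\le\kappa/2$.

Let $\omega=(\omega_k)_{k\ge0}$ be a random sequence with $\omega_k$ uniform on $\mathbb R^{2d}/\Gamma_k$ and $\omega_{k+1}\equiv\omega_k$ modulo $\Gamma_k$. Take independent copies $\omega^1,\omega^2$, independent of all other randomness. Let $Z^i$ start at the origin and follow §4.2, except that level $k$ applies its rule to $(Y,V)-\omega^i_k$.

The rule of level $k$ depends only on the state modulo $\Gamma_k$. So, given $\omega^i$ and up to time $\tau_{N+1}$, the process $\tilde Z^i_t=Z^i_t-\Theta_t\omega^i_N$ is that of §4.2 with another initial state. It therefore satisfies (4.7).

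For $\tau_N\le t<\tau_{N+1}$, $N\ge1$, declare $(t,z)\in A$ if
$$\operatorname{rk}_t(z-\Theta_t\omega^1_N)\le\operatorname{rk}_t(z-\Theta_t\omega^2_N).$$
If $(t,Z^1_t)\notin A$, then $Z^1_t-\Theta_t\omega^2_N\in E_{\operatorname{rk}_t(\tilde Z^1_t)}(t)$. The variable $\omega^2_N$ is uniform and independent of $(Z^1,\omega^1)$. So this event has probability at most $\mathbb E\operatorname{dens}E_{\operatorname{rk}_t(\tilde Z^1_t)}(t)$. The event $(t,Z^2_t)\in A$ is treated symmetrically.

Summing (4.7) over $N$ shows that $\int_0^\infty p(t)\,dt$ has finite mean over $(\omega^1,\omega^2)$. Fix a pair for which it is finite. This proves Proposition 2, and hence Theorem A. ∎

## 5. Compactness of the position law for $s$ near 1

Notation from Section 4 is no longer in force. From now on $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the operator norm.

Let $\mathcal V$ be the class of balanced processes $V$ on $[0,1]$ with $V_0=0$ and
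$$N_t=a_t(h)\mathbf 1_{|h|\le1}\,\nu(dh),\qquad\lambda\le a_t\le\Lambda.$$
They are martingales with $\mathbb E|V_t-V_u|^2\le C|t-u|$. Put $X_t=\int_0^tV_u\,du$. Let $\rho_V$ be the law of $(t,X_t)$ when $t$ is uniform in $[0,1]$.

**Proposition 8.** *There is $\alpha_*(d)<2$ such that, for $\alpha\in(\alpha_*,2)$ and all $\lambda,\Lambda$, the measures $\rho_V$, $V\in\mathcal V$, have densities forming a relatively compact subset of $L^1([0,1]\times\mathbb R^d)$.*

The idea is that $[V]$ is nearly linear on most scales, so that $(X,V)$ is nearly Gaussian on those scales. That an averaged coefficient cannot oscillate on many scales also underlies the second-order proof in [L+]. Here we average along each path and measure oscillation by a determinant. This makes the threshold independent of $\Lambda/\lambda$.

**Lemma 9.** *Given $\epsilon,r_1,r_2>0$, the following holds for all sufficiently small $\epsilon_2>0$. If $W$ is balanced, $W_0=0$, $\theta\in[\epsilon,1]$ and $x,v\in\mathbb R^d$, then*
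$$\mathbb P\Big(\sup_{u\le\theta}\|[W]_u-uI\|\le\epsilon_2,\ \Big|\int_0^\theta W_u\,du-x\Big|\le r_1,\ |W_\theta-v|\le r_2\Big)\le C_d\,\epsilon^{-2d}(r_1r_2)^d .$$

*Proof.* Delete the jumps with $|h|^2>2\epsilon_2$. Stop at time $\theta$, or earlier if the quadratic variation deviates from $uI$ by more than $\epsilon_2$. Then continue with an independent Brownian motion.

The resulting martingale equals $W$ up to time $\theta$ on the event in question. Its jumps are at most $\sqrt{2\epsilon_2}$, and its quadratic variation stays within $3\epsilon_2$ of $uI$. By the martingale central limit theorem [EK, Theorem 7.1.4], any sequence of such martingales with $\epsilon_2\to0$ converges in law to Brownian motion.

For Brownian motion, $(\int_0^\theta W,W_\theta)$ has density at most $C_d\theta^{-2d}$. Uniformity in $(\theta,x,v)$ follows by tightness and passing to subsequences. ∎

**Lemma 10.** *For $\epsilon\in(0,1/10)$ there are an integer $T$ and a number $\alpha_*<2$, depending only on $d$ and $\epsilon$, with the following property. Let $\alpha>\alpha_*$, $V\in\mathcal V$, $n\ge1$ and $\sigma=T^{-n}$. There are events $\Omega_t$, for $t\in D_n:=\sigma\mathbb Z\cap[0,1)$, such that*
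$$\sigma\sum_{t\in D_n}\mathbb P(\Omega_t^c)\le C\sigma^\delta,\tag{5.1}$$
$$\mathbb P\big(\Omega_t,\ |X_t-x|\le\sigma^{3/2+\epsilon},\ |V_t-v|\le\sigma^{1/2+\epsilon}\big)\le C\sigma^{2d-(12d+2)\epsilon}\tag{5.2}$$
*for all $x,v$. The constants $C,\delta>0$ depend only on $d,\epsilon,\alpha,\lambda,\Lambda$.*

*Proof.* We choose constants in the order $R,T,\epsilon_2,\epsilon_1,L,\epsilon_3$. All of them depend only on $d$ and $\epsilon$. We take $T\ge16$, $T^\epsilon\ge2$ and $\epsilon_2\le1/(2T)$.

For $t\in D_n$ and $0\le k\le n$, put
$$t_k=T^{-k}\lfloor T^kt\rfloor,\qquad I_k=(t_k,t_k+T^{-k}],\qquad A_k=[V](I_k).$$
These matrices are almost surely positive definite, and they decrease with $k$. Write $A_k(u)=[V]\big((t_k,t_k+uT^{-k}]\big)$. Call $I_k$ *flat* if
$$\|A_k^{-1/2}A_k(u)A_k^{-1/2}-uI\|\le\epsilon_1\qquad(0\le u\le1).$$

Call $k\in\{1,\dots,n-1\}$ *regular* if $I_{k-1}$ is flat and the $k$th and $(k+1)$st base-$T$ digits of $t$ are at least $\epsilon T$. For such $k$, the interval $(t_k-T^{-k},t_k]$ lies in $I_{k-1}$. Let $H_k$ be the quadratic variation of $V$ over it; this matrix is $\mathcal F_{t_k}$-measurable. If $\epsilon_1$ is small, regularity implies
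$$\|H_k^{-1/2}A_k(u)H_k^{-1/2}-uI\|\le\epsilon_2\qquad(0\le u\le1),\tag{5.3}$$
and hence
$$A_{k+1}\le\tfrac2TH_k\le\tfrac14A_k.\tag{5.4}$$

A regular $k$ is *tame* if every coordinate of $H_k^{-1/2}(V_u-V_{t_{k+1}})$ is at most $RT^{-1/2}$ in absolute value for $u\in[t_{k+1},t]$. Otherwise it is *wild*. Let $\Omega_t$ be the event that $A_n\ge\sigma^{1+2\epsilon}I$ and at least $(1-6\epsilon)n-L-1$ indices are tame.

**Proof of (5.2).** Suppose the event in (5.2) occurs and $k$ is tame. By (5.4), $H_k\ge\frac T2\sigma^{1+2\epsilon}I$. Also $\sigma$ and $t-t_{k+1}$ are at most $T^{-k-1}$. Tameness therefore gives
$$|H_k^{-1/2}(V_{t_{k+1}}-v)|\le C_dRT^{-1/2},$$
$$T^k\big|H_k^{-1/2}\big(X_{t_{k+1}}-x+(t-t_{k+1})v\big)\big|\le C_dRT^{-3/2}.$$
Let $F_k\in\mathcal F_{t_{k+1}}$ be the event that these two inequalities hold and that (5.3) holds for $u\le\theta:=T^k(t_{k+1}-t_k)$. The digit condition gives $\theta\ge\epsilon$.

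Apply Lemma 9, conditionally on $\mathcal F_{t_k}$, to $W_u=H_k^{-1/2}(V_{t_k+uT^{-k}}-V_{t_k})$. For large $T$ it gives
$$\mathbb P(F_k\mid\mathcal F_{t_k})\le C_d\,\epsilon^{-2d}R^{2d}T^{-2d}\le T^{-2d+\epsilon}.$$
Multiply over the tame indices, and sum over the at most $2^n\le\sigma^{-\epsilon}$ possible sets of them. This proves (5.2).

**Proof of (5.1).** Let $t$ be uniform in $D_n$ and independent of $V$. We show that each of four exceptional events has probability exponentially small in $n$.

*(i) Small digits.* The digits of $t$ are independent and uniform. For large $T$, Hoeffding's inequality shows that, with exponentially small exception, at most $2\epsilon n$ digits are below $\epsilon T$. These affect at most $4\epsilon n$ indices.

*(ii) Wild indices.* Fix $t$, a set $K$ of indices satisfying the digit condition, and signed coordinate vectors $e_k$. Let $\mathcal M_k$ be the process $T^{1/2}e_k\cdot H_k^{-1/2}(V_u-V_{t_{k+1}})$ on $[t_{k+1},t]$, stopped when it exceeds $R$.

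Suppose all $k\in K$ are regular. If $k'$ is the $i$th successor of $k$ in $K$, with $i\ge0$, then (5.4) gives $A_{k'+1}\le4^{-i}\frac2TH_k$. Hence $[\mathcal M_k](I_{k'+1})\le2\cdot4^{-i}$. The process $\mathcal M_{k'}$ moves only in $I_{k'+1}$, so Cauchy–Schwarz gives $|[\mathcal M_k,\mathcal M_{k'}]|\le2\cdot2^{-i}$. Thus $[\sum_K\mathcal M_k]\le6|K|$.

By Lemma 1, all $k\in K$ are wild with probability at most $(2d\,e^{-R^2/12})^{|K|}$. For $R=R(d,\epsilon)$ large, more than $\epsilon n$ indices are wild with probability at most $2^{-n}$.

*(iii) Intervals that are not flat.* For a fixed path, $\bar A_k=T^kA_k$ is a martingale with respect to the digits of $t$. The function $\Phi=\det^{1/(2d)}$ is concave on nonnegative matrices. It satisfies $\Phi(A)\le\frac12(1+\operatorname{tr}A/d)$, with equality only at $A=I$.

Choose $L$ with $T^{-L}\le\epsilon_1/4$. Given $I_k$, the $T^L$ possible values of $\bar A_k^{-1/2}\bar A_{k+L}\bar A_k^{-1/2}$ are nonnegative and have mean $I$. If all are within $\epsilon_1/4$ of $I$, then $I_k$ is flat, by monotonicity of $A_k(u)$. By compactness there is $c_1=c_1(d,\epsilon)>0$ such that
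$$\mathbb E_t\big[\Phi(\bar A_{k+L})\mid I_k\big]\le e^{-c_1}\Phi(\bar A_k)\quad\text{whenever $I_k$ is not flat}.$$
Here $\mathbb E_t$ averages over $t$ only.

Let $m_j$ count the $k\le n-L$ with $k\equiv j\pmod L$ for which $I_k$ is not flat. Iterating the last inequality, and using concavity at the other steps, gives
$$\mathbb E\big[e^{c_1m_j}\Phi(\bar A_n)\big]\le\mathbb E\,\Phi(A_0)\le C.$$
Choose $\epsilon_3\in(0,2\epsilon]$ with $T^{\epsilon_3}\le e^{c_1\epsilon/L}$. Then
$$\mathbb P\Big(\sum_jm_j>\epsilon n,\ \bar A_n\ge\sigma^{\epsilon_3}I\Big)\le CLe^{-c_1\epsilon n/L}\sigma^{-\epsilon_3/2}\le CL\sigma^{\epsilon_3/2}.$$

*(iv) Small quadratic variation.* Set $\alpha_*=2/(1+\epsilon_3)$ and $r=2\sigma^{(1+\epsilon_3)/2}$. We may assume $n$ is large. Let $e_1,\dots,e_d$ be the standard basis. If $V$ has a jump in each ball $B(re_i,r/(2\sqrt d))$ during $I_n$, then
$$A_n\ge\tfrac14r^2I=\sigma^{1+\epsilon_3}I.$$
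Since $a_t\ge\lambda$, this fails with probability at most $d\exp(-\sigma r^{-\alpha}/C)$. For $\alpha>\alpha_*$, the quantity $\sigma r^{-\alpha}$ is a constant times a negative power of $\sigma$.

Outside these four events, $\Omega_t$ holds. ∎

*Proof of Proposition 8.* We combine a short-time approximation, in the spirit of [DF], with the $L^2$ velocity averaging argument of [GLPS]. Here $c$ depends only on $d$.

Fix $n$, and let $\sigma=T^{-n}$. Put $\Omega'_t=\Omega_t\cap\{\sup_{[0,1]}|V|\le\sigma^{-\epsilon}\}$. Obtain $(\tilde X_t,\tilde V_t)$ by adding to $(X_t,V_t)$ an independent uniform point of $B_{\sigma^{3/2+\epsilon}}\times B_{\sigma^{1/2+\epsilon}}$. By (5.2), its law restricted to $\Omega_t'$ has a density $p_t\le C\sigma^{-c\epsilon}$, supported in $|x|,|v|\le2\sigma^{-\epsilon}$. Define
$$\tilde\rho(t+u,x)=\int p_t(x-uv,v)\,dv\qquad(t\in D_n,\ 0\le u<\sigma).$$

Let hats denote the Fourier transform in $x$. Use Plancherel in the component of $v$ parallel to $\xi$, and Cauchy–Schwarz in the other components. This gives
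$$\int_{\mathbb R}\Big|\int e^{-iu\xi\cdot v}\hat p_t(\xi,v)\,dv\Big|^2du\le\frac{C\sigma^{-c\epsilon}}{|\xi|}\int|\hat p_t(\xi,v)|^2dv .$$
Summing over the $\sigma^{-1}$ values of $t$, we get $\iint|\xi|\,|\hat{\tilde\rho}|^2\,d\xi\,dt\le C\sigma^{-1-c\epsilon}$.

Let $\phi_n$ be a standard mollifier in $x$ at scale $T^{-5n/4}$, and put $\psi_n=\phi_{n+1}-\phi_n$. Then $|\hat\psi_n|^2\le C\sigma^{5/4}|\xi|$. Plancherel and the bound on the support give
$$\|\psi_n*\tilde\rho\|_{L^1}\le C\sigma^{1/8-c\epsilon}.$$
Also $\mathbb E|X_{t+u}-\tilde X_t-u\tilde V_t|\le C\sigma^{3/2}$ and $\|\nabla\psi_n\|_{L^1}\le C\sigma^{-5/4}$. With (5.1) and Doob's inequality, this gives
$$\|\psi_n*(\rho_V-\tilde\rho)\|_{L^1}\le C\big(\sigma^{1/4}+\sigma^\delta+\sigma^{2\epsilon}\big).$$

Fix $\epsilon=\epsilon(d)$ with $c\epsilon<1/8$. Then $\|\psi_n*\rho_V\|_{L^1}$ decays geometrically. So $\rho_V\in L^1$, and $\phi_n*\rho_V\to\rho_V$ in $L^1$ uniformly over $\mathcal V$. For fixed $n$, the functions $\phi_n*\rho_V$ are uniformly bounded, uniformly Lipschitz in $(t,x)$, and tight. They are therefore relatively compact in $L^1$, and so are the $\rho_V$. ∎

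## 6. Proof of Theorem B

Let $s_*=\alpha_*/2$ and $s>s_*$. As in [BL], one jump suffices to randomize the velocity. Proposition 8 supplies the missing control of the position.

**Lemma 11.** *There is $n=n(d,\alpha,\lambda,\Lambda)$ with the following property. Let $u:[0,1]\times\mathbb R^{2d}\to[0,1]$ be continuous, and $C^2$ on $[0,1]\times\bar B_{2n}\times\bar B_{2n}$. Suppose $|\mathcal K_au|\le1/n$ on $[0,1]\times B_n\times B_n$ for some $a\in\mathcal A(\lambda,\Lambda)$. Then the oscillation of $u$ on $[0,\frac12]\times B_1\times B_1$ is at most $1-1/n$.*

*Proof.* Otherwise there are counterexamples $(u_n,a_n)$ for every $n$, and points $z_n,z_n'$ of the small cylinder with $u_n(z_n)\to0$ and $u_n(z_n')\to1$. Let $\bar u_n(t,x)$ be the average of $u_n$ over $2<|v|<3$. Pass to a subsequence so that $z_n$ and $z'_n$ converge, and $\bar u_n\rightharpoonup w$ weakly-$*$ in $L^\infty((\frac12,1)\times\mathbb R^d)$.

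We show that $w=0$. The same argument applied to $1-u_n$ gives $w=1$, a contradiction.

*Step 1: processes.* Let $\Pi$ be a Poisson measure with intensity $dt\,\nu(dh)\,dy$, where $y\in[0,\Lambda]$. Starting from a space-time point $z$, divide time into short steps. During each step, let $V$ jump by $h$ at those points of $\Pi$ with $y\le a_n(z^\circ,h)$, where $z^\circ$ is the space-time state at the start of the step. This defines an admissible process $Z$.

For fixed $n$, the functions $\mathcal K_{a_n(z^\circ,\cdot)}u_n$ are equicontinuous on $[0,1]\times\bar B_n\times\bar B_n$ as $z^\circ$ varies. So, if the steps are short enough, freezing the kernel causes an expected error at most $1/n$ in Itô's formula, up to the exit time from this set. The probability of leaving $B_n\times B_n$ before time $1$ tends to zero. Hence, for stopping times $\varsigma\le1$,
$$\mathbb E\,u_n(\varsigma,Z_\varsigma)\le u_n(z)+o(1),\tag{6.1}$$
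uniformly for $z$ in bounded sets.

*Step 2: small values near every point.* Fix $t_0\in(\frac12,1)$ and a nonempty open set $O\subset\mathbb R^{2d}$. Two suitable nonzero jumps, at distinct times in $(\frac12,t_0)$, steer the free trajectory from $\lim z_n$ into $O$ at time $t_0$.

Fix a small $\varrho>0$. With positive probability, independent of $n$, the measure $\Pi$ has exactly two points with $|h|>\varrho$ and $t\le1$, both have $y\le\lambda$, and they are close to the prescribed jumps. Conditionally on these points, the remaining jumps form a martingale of variance at most $C\varrho^{2-\alpha}$.

So the process started at $z_n$ satisfies $\liminf_n\mathbb P(Z_{t_0}\in O)>0$. By (6.1), $\inf_Ou_n(t_0,\cdot)\to0$. A diagonal argument gives, for each $x_0$, points $(x_n,v_n)\to(x_0,0)$ with $u_n(t_0,x_n,v_n)\to0$.

*Step 3: one jump.* Fix a small $r>0$ and start $Z$ at $(t_0,x_n,v_n)$. Let $Z'$ be built in the same way, using only the points of $\Pi$ with $|h|\le r$. Let $\varsigma$ be the first time after $t_0$ at which $\Pi$ has a point with $|h|>r$. That point is independent of $Z'$, and $Z=Z'$ before $\varsigma$. Therefore, for some $c>0$,
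$$\mathbb E\big[u_n(\varsigma,Z_\varsigma);\ \varsigma\le t_0+r^\alpha\big]\ge c\,\mathbb E\int_{t_0}^{t_0+r^\alpha}\mathbf 1_{|V'_t|\le1}\,\bar u_n(t,X'_t)\,dt .$$
The left side tends to zero by (6.1). On this time interval, $\mathbb P(|V'_t|>1)\le Cr^2$ for large $n$.

The process $r^{-1}(V'_{t_0+r^\alpha t}-v_n)$ belongs to $\mathcal V$. Let $\mathcal C$ be the compact closure in $L^1$ of the family in Proposition 8. Along a subsequence, the associated densities converge strongly to some $\rho^r\in\mathcal C$. Pairing this with the weak-$*$ convergence of $\bar u_n$ gives
$$\iint\rho^r(t,x)\,w(t_0+r^\alpha t,\ x_0+r^{1+\alpha}x)\,dt\,dx\le Cr^2.$$

For almost every $(t_0,x_0)$, the rescaled $w$ tends to $w(t_0,x_0)$ in $L^1_{\rm loc}$ as $r\to0$. This is Lebesgue's differentiation theorem for these anisotropic dilations. Since $\mathcal C$ is a compact set of probability densities and $w$ is bounded, the left side tends to $w(t_0,x_0)$. Hence $w=0$ almost everywhere. ∎

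It remains to iterate. Let $Q_r^+=[0,r^\alpha)\times B_{r^{1+\alpha}}\times B_r$, and take $n$ from Lemma 11. Choose $R$ and $\kappa\in(0,1)$ with
$$[0,1]\times\bar B_{2n}\times\bar B_{2n}\subset Q^+_{R/2},\qquad Q^+_{\kappa R}\subset[0,\tfrac12]\times B_1\times B_1 .$$
By time reversal, Galilean invariance, scaling and linearity, it suffices to consider $u$ with $0\le u\le1$ on $[0,R^\alpha)\times B_{R^{1+\alpha}}\times\mathbb R^d$ and $|\mathcal K_au|\le1/(2n)$ on $Q_R^+$.

We claim that, for small $\vartheta\in(0,\alpha)$, the sets $u(Q^+_{\kappa^jR})$ lie in nested intervals of length $\kappa^{j\vartheta}$. Assume this up to index $j$. Rescale by $\kappa^j$, and normalize the $j$th interval to $[0,1]$. The new function $\tilde u$ satisfies the same differential inequality, with another coefficient in $\mathcal A(\lambda,\Lambda)$. For $(t,x)$ in the range of $Q_R^+$ and $|v|\ge R$, the induction hypothesis gives
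$$\operatorname{dist}(\tilde u,[0,1])\le\big(|v|/\kappa R\big)^\vartheta-1 .$$

Truncate $\tilde u$ to $[0,1]$. This does not change it on $Q_R^+$. For $|v|\le n$, it changes the nonlocal term by at most
$$C\int_{|v'|\ge R}\Big[\big(|v'|/\kappa R\big)^\vartheta-1\Big]\,\nu(dv'),$$
which is at most $1/(2n)$ for small $\vartheta$. After a cutoff in $x$ outside $\bar B_{2n}$, Lemma 11 applies. So the oscillation of $\tilde u$ on $Q^+_{\kappa R}$ is at most $1-1/n$. This is at most $\kappa^\vartheta$ for small $\vartheta$, and the induction closes.

Applying the claim at every point of $Q_{1/2}$ gives the Hölder estimate in the kinetic distance. The Euclidean estimate follows with a smaller exponent. This proves Theorem B. ∎

## References

[AN] P. Auscher, L. Niebel, *Existence and upper bounds of fundamental solutions to kinetic equations with rough non-local diffusion*, arXiv:2610.06214.

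[BL] R. Bass, D. Levin, *Harnack inequalities for jump processes*, Potential Anal. 17 (2002).

[CS] L. Caffarelli, L. Silvestre, *Regularity theory for fully nonlinear integro-differential equations*, Comm. Pure Appl. Math. 62 (2009).

[DF] A. Debussche, N. Fournier, *Existence of densities for stable-like driven SDE's with Hölder continuous coefficients*, J. Funct. Anal. 264 (2013).

[dlP] V. de la Peña, *A general class of exponential inequalities for martingales and ratios*, Ann. Probab. 27 (1999).

[EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

[Gr] F. Grube, *Pointwise estimates of the fundamental solution to the fractional Kolmogorov equation*, arXiv preprint, November 2024.

[Gy] I. Gyöngy, *Mimicking the one-dimensional marginal distributions of processes having an Itô differential*, Probab. Theory Related Fields 71 (1986).

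[HaZ] Z. Hao, X. Zhang, *Harnack estimates for nondivergence kinetic equations*, arXiv:2609.15534.

[HoZ] H. Hou, X. Zhang, *Heat kernel estimates for nonlocal kinetic operators*, arXiv:2410.18614.

[IS1] C. Imbert, L. Silvestre, *The weak Harnack inequality for the Boltzmann equation without cut-off*, J. Eur. Math. Soc. 22 (2020).

[IS2] C. Imbert, L. Silvestre, *The Schauder estimate for kinetic integral equations*, Anal. PDE 14 (2021).

[IS3] C. Imbert, L. Silvestre, *Regularity for the Boltzmann equation conditional to macroscopic bounds*, EMS Surv. Math. Sci. 7 (2020).

[JX] Y. Jiang, L. Xu, *A counterexample to integral Aleksandrov–Bakelman–Pucci estimates for a nonlocal operator*, arXiv:2610.16162.

[KW] M. Kassmann, M. Weidner, *The Harnack inequality fails for nonlocal kinetic equations*, Adv. Math. 459 (2024).

[L+] A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, *An Aleksandrov estimate for kinetic equations with rough coefficients*, arXiv:2610.13921.

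[Si] L. Silvestre, *Regularity estimates and open problems in kinetic equations*, arXiv:2204.06401.

[SS] R. Schwab, L. Silvestre, *Regularity for parabolic integro-differential equations with very irregular kernels*, Anal. PDE 9 (2016).
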